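\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\qed}{\hfill\rule{1ex}{1ex}\medskip}
\newcommand{\proof}{\noindent{\it Proof}: }
\newtheorem{prop}{Proposition}

\begin{document}

\title{Conformal Invariance of Critical Long-Range $\vp^4_3$ Theory\\ from Flow Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
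\maketitle

\begin{abstract}
We consider the weakly coupled $\vp^4$ model on $\Z^3$ with ferromagnetic interaction $|x-y|^{-3-\al}$, where $\al$ lies slightly above $3/2$. We prove that at the critical point the field has a scaling limit, and that this limit is non-Gaussian, reflection positive and invariant under the full M\"obius group. The proof is nonperturbative. It rests on a Wilson flow equation in position space, set up so that the model is ferromagnetic on every scale. Correlation inequalities then control large fields, and no cluster expansion is needed. The violation of the conformal Ward identity solves the linearized flow equation, and our bounds force it to vanish.
\end{abstract}

\section{Introduction}

A critical ferromagnet is expected to be described at long distances by a conformal field theory. For the planar Ising model this is a theorem [CHI], proved by methods tied to two dimensions. In three dimensions the natural first candidate is the long-range model of Fisher, Ma and Nickel [FMN], whose spins interact through $|x-y|^{-3-\al}$. For $\al\le 3/2$ its scaling limits are Gaussian, see [Pan]. For $\al=(3+\ep)/2$ with small $\ep>0$ it should be governed by a non-Gaussian fixed point with coupling of order $\ep$.

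Brydges, Mitter and Scoppola [BMS] constructed such a fixed point of a renormalization group map, and Abdesselam [Ab1] constructed the trajectory joining it to the Gaussian one. For the lattice model with a fractional Laplacian, Slade [Sla] obtained critical exponents to first order in $\ep$, and Lohmann, Slade and Wallace [LSW] determined the decay of the critical two-point function. The scale invariant field itself was constructed in a hierarchical version [ACG]. A fermionic analogue of the fixed point is treated in [GMR]. Paulos, Rychkov, van Rees and Zan [PRRZ] derived conformal invariance to all orders of the formal $\ep$-expansion. Existence and conformal invariance of the scaling limit were put forward as mathematical conjectures in [Ab2]. To our knowledge they have remained open, and no lattice ferromagnet in three dimensions has been shown to have a non-Gaussian, conformally invariant limit.

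We prove both statements for the elementary field of the lattice $\vp^4$ model, when $\ep$ and the bare coupling are small. At the critical point the field, rescaled with dimension $(3-\ep)/4$, converges in law and with all moments. The limit does not depend on the bare coupling. It is non-Gaussian, reflection positive and M\"obius invariant. The precise statement is the Theorem in Section 7. We do not construct composite fields, and we make no claim about short-range models.

Our starting point is the work of Kopper and M\"uller [KoM\"u] on perturbative $\vp^4_4$ theory on Riemannian manifolds. They analyse the flow equations [Pol] entirely in position space. One argument of each Schwinger function is kept as a root, and the others are folded with test functions. Taylor expansion of the test functions at the root separates the relevant terms from remainders which gain powers of the scale ratio, and the two are integrated in opposite directions. This scheme accommodates position dependent coefficients, which is what a special conformal transformation produces. We apply it to the whole rooted generating functional instead of its perturbative coefficients.

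To do so we need bounds at arbitrarily large fields. We let the flow switch on the ferromagnetic couplings in the order of their range, as Hutchcroft [Hut] does for long-range percolation. The inequality of Ding, Song and Sun [DSS] then bounds the two-point function in any external field by its value in zero field. This inequality was first combined with the flow equation by Bauerschmidt and Dagallier [BaDa], to prove log-Sobolev inequalities. We show that it makes the linearized flow contract large fields, distant arguments and high derivatives. Three further ideas are borrowed. The stochastic representation of the flow is that of [BaBo], [GuMe]. The use of a strong and a weak norm follows Keller and Liverani [KeLi]. The reduction of conformal invariance to the absence of a vector eigenperturbation with exponent one is the physical argument of Delamotte, Tissier and Wschebor [DTW], which we make rigorous for this model.

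Section 2 defines the model and lists the correlation inequalities we use. Section 3 contains the flow equation and bounds uniform in the field. In Section 4 we introduce test functions and norms. Section 5 separates the relevant terms and proves the main estimate, on the linearized flow. In Section 6 we control the critical trajectory and show that it converges to a unique fixed point. Section 7 derives conformal invariance. Two algebraic identities are verified in the Appendix.

\section{The model and correlation inequalities}

Let $0<\ep\le 1/100$ and set
\[
\al=\frac{3+\ep}{2},\qquad \De=\frac{3-\ep}{4},\qquad \De'=3-\De .
\]
Then $\De'=\al+\De$, $2\De'=3+\al$ and $\ep=\al-2\De$. For flow parameters $s\le t$ we always write $\ell=e^t$ and $L=e^{t-s}$. Constants $c,C>0$, and those implied by $O(\cdot)$, do not depend on $\ep$, on the couplings, on the scale or on the volume.

For $\la>0$, $\nu\in\R$ and finite $\Lambda\subset\Z^3$, the model is the probability measure on $\R^\Lambda$ with density proportional to
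\begin{equation}\label{model}
\exp\Big(\frac12\sum_{x\ne y}\frac{\vp_x\vp_y}{|x-y|^{3+\al}}
-\sum_x\Big[\frac{\la}{4}\vp_x^4+\frac{\kappa_0+\nu}{2}\vp_x^2\Big]\Big),
\qquad \kappa_0=\sum_{x\in\Z^3\setminus 0}|x|^{-3-\al}.
\end{equation}
Fix a smooth radial function $\beta\ge0$ on $\R^3$ which is positive exactly for $|x|<1/2$. Put
\begin{equation}\label{jt}
j_t(x-y)=\ell^{-2\De'-3}\int_{\R^3}\beta\Big(\frac{x-z}{\ell}\Big)\beta\Big(\frac{y-z}{\ell}\Big)dz ,
\end{equation}
and multiply $\beta$ by a constant so that $\int_\R j_t(x)\,dt=|x|^{-3-\al}$. The function $j_t$ vanishes for $|x|\ge\ell$. Hence $J_t=\int_0^tj_r\,dr$ satisfies $J_\infty(x)=|x|^{-3-\al}$ on $\Z^3\setminus0$. With $\kappa=\kappa_0+J_\infty(0)$ and $\vp(h)=\sum_xh(x)\vp_x$, let $\av{\cdot}^\Lambda_{t,h}$ be the expectation with density proportional to
\[
\exp\Big(\frac12\sum_{x,y}J_t(x-y)\vp_x\vp_y
-\sum_x\Big[\frac{\la}{4}\vp_x^4+\frac{\kappa+\nu}{2}\vp_x^2\Big]+\vp(h)\Big).
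\]
For $t=\infty$ and $h=0$ this is (\ref{model}). For $t=0$ it is a product measure.

The following facts hold for finite Ising models with ferromagnetic pair interactions. They extend to $\av{\cdot}^\Lambda_{t,h}$ by the approximation of Simon and Griffiths [SiGr]. A semicolon denotes a covariance.
\begin{itemize}
\item[(I1)] Griffiths [GlJa]: at $h=0$, expectations and covariances of monomials are nonnegative. So moments increase with $\Lambda$, $t$ and $-\nu$.
\item[(I2)] FKG [GlJa]: for all real $h$, increasing functions have nonnegative covariance.
\item[(I3)] Lebowitz [GlJa]: at $h=0$, the joint cumulant of any four spins is nonpositive.
\item[(I4)] [DSS]: for all real $h$, of any signs, $\av{\vp_x;\vp_y}^\Lambda_{t,h}\le\av{\vp_x\vp_y}^\Lambda_{t,0}$.
\item[(I5)] [CJN]: the cumulant in (I3) is nonincreasing in every pair coupling, hence in $t$.
\end{itemize}
We use (I5) only to show that the limit is not Gaussian. Define
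\[
S_t(x)=\lim_{\Lambda\uparrow\Z^3}\av{\vp_0\vp_x}^\Lambda_{t,0},\qquad
\chi_t=|S_t|,\qquad \nu_c=\inf\{\nu:\chi_\infty<\infty\}.
\]
Here and below nonnegative kernels are identified with measures, and $|\cdot|$ is the total mass. By (I1) and (I3) the finite volume two-point matrices obey, entrywise, $0\le\pa_tS\le Sj_tS$ and $0\le-\pa_\nu S\le S^2$. Passing to the limit, in the second case through the maximal row sums, we get
\begin{gather}
S_t\le S_s+\int_s^tS_r*j_r*S_r\,dr,\label{leb}\\
\big|\chi_t(\nu)^{-1}-\chi_s(\nu')^{-1}\big|\le\int_s^t|j_r|\,dr+|\nu-\nu'| .\label{lip}
\end{gather}
The two-point function for $\la=\nu=0$ is $G_t=(\kappa-J_t)^{-1}\ge0$. It satisfies
\begin{equation}\label{gauss}
\dot G_t=G_t*j_t*G_t,\qquad |G_t|^{-1}=\int_t^\infty|j_r|\,dr,\qquad
|G_t|\asymp|j_t|^{-1}\asymp\ell^{\al}.
\end{equation}

\section{The flow equation and a priori bounds}

Our basic object is the magnetization at the origin, as a functional of an external field $h:\R^3\to\R$. For any functional $F$ we write $F_x(h)=F(\tau_xh)$, where $\tau_xh=h(\cdot+x)$. Its derivatives are $D^nF(h)[\psi_1,\dots,\psi_n]$.

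The symbol $\int_x$ means the sum over $\Z^3$ in the {\it lattice case}, where $t\ge0$. It means the Lebesgue integral in the {\it continuum case}, where $t\in\R$. Let $c(y,z)$ be a smooth symmetric kernel of finite range, with derivatives of polynomial growth. We put $(cf)(y)=\int_zc(y,z)f(z)$, a smooth function on $\R^3$, and we write $D^2_cF$ for the pairing of the kernel of $D^2F$ with $c$. Thus $cF$ denotes $c$ applied to $z\mapsto F_z(h)$. Set
\[
\cN_c(m)_x=\tfrac12D^2_cm_x+Dm_x[cm].
\]
In the lattice case all functionals depend only on $h|_{\Z^3}$, and on $\Z^3$ the function $j_tf$ is the usual convolution $j_t*f$.

\begin{prop}\label{P1}
Assume $\chi_r\le1.01\,|G_r|$ for $0\le r\le t$. Then $m_t(h)=\lim_\Lambda\av{\vp_0}^\Lambda_{t,h}$ exists for every $h$ of polynomial growth, and
\begin{gather}
\pa_tm=\cN_{j_t}(m),\label{flow}\\
|Dm_t(h)[\psi]|\le(S_t*|\psi|)(0),\qquad \int_x\psi(x)\,Dm_x[\psi']=\int_x\psi'(x)\,Dm_x[\psi],\label{dom}\\
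|D^nm_t(h)[\psi_1,\dots,\psi_n]|\le C_{n,q}\,\ell^{-\De}\prod_{i=1}^n\sup_x\frac{\ell^{\De'}|\psi_i(x)|}{(1+|x|/\ell)^q}\qquad(n\ge1,\ q\ge0).\label{apri}
\end{gather}
The symmetry relation is for compactly supported $\psi,\psi'$. The bounds are uniform in $h$. Where the assumption holds, $m_t(h)$ and its derivatives are continuous in $(t,\nu)$.
\end{prop}

\proof
A) {\it Moments of $S_t$.} By (\ref{gauss}), $|S_r||j_r|\le1.01\,\pa_r\log|G_r|$. Therefore
\begin{equation}\label{mass}
\exp\int_s^t|S_r||j_r|\,dr\le CL^{1.01\al}.
\end{equation}
For even $p\ge2$ let $M_p(t)=\sum_xx_1^pS_t(x)$, so that $M_p(0)=0$. It is finite, by (\ref{leb}) and Gronwall's lemma with the weights $\min(|x|^p,R)$, $R\to\infty$. We claim $M_p(t)\le C_p\ell^{\al+p}$. Assume this for the lower even moments. Odd moments vanish, so the multinomial formula and (\ref{leb}) give $\dot M_p\le2|S_t||j_t|M_p+C_p\ell^{\al+p}$. The claim follows from (\ref{mass}), because $2.02\,\al<\al+2$.

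B) {\it Derivatives in finite volume.} The inequality in (\ref{dom}) follows from (I2) and (I4), and the symmetry is that of a covariance. Tile space by cubes of side $\ell$. Let first $\psi_i$ be supported in a cube $B_i$, with $|\psi_i|\le\ell^{-\De'}$. In any real field the variance of $\vp(\psi_i)$ is at most $C\ell^{3-2\De'}\chi_t\le C$. By A), for every $p$,
\begin{equation}\label{far}
|Dm(h)[\psi_i]|\le C_p\,\ell^{-\De}\big(1+{\rm dist}(0,B_i)/\ell\big)^{-p}.
\end{equation}
For small real $\theta_1,\dots,\theta_n$ put $Y=\sum\theta_i\vp(\psi_i)$. The variance bound gives $|\av{e^{iY}}_{t,h}|\ge1/2$, and
\[
m\Big(h+i\sum\theta_i\psi_i\Big)-m(h)=\frac{\av{\vp_0;e^{iY}}_{t,h}}{\av{e^{iY}}_{t,h}} .
\]
The functions $\sum|\theta_i|\vp(|\psi_i|)\pm\cos Y$ are increasing, and likewise with $\sin Y$. As in [New], (I2) and (\ref{dom}) therefore bound the numerator by $C\ell^{-\De}$. This holds for every real $h$. By Cauchy's estimate, all derivatives of positive order of $\theta\mapsto m(h+\sum\theta_i\psi_i)$ are $O(\ell^{-\De})$ on $\R^n$.

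Now take for $f$ the first derivative in the direction belonging to the most distant cube. The interpolation inequality $\|\nabla^kf\|_\infty^2\le C\|f\|_\infty\|\nabla^{2k}f\|_\infty$ and (\ref{far}) show that $\ell^\De D^nm[\psi_1,\dots,\psi_n]$ decays faster than any power of $\max_i{\rm dist}(0,B_i)/\ell$. Summation over the cubes proves (\ref{apri}).

C) {\it Infinite volume.} For $\Lambda\subset\Lambda'$ condition on the spins in $\Lambda'\setminus\Lambda$. By (\ref{dom}) the two magnetizations differ by at most
\[
\sum_{y\in\Lambda,\,z\notin\Lambda}S_t(y)J_t(y-z)\big((S_t*|h|)(z)+S_t(0)^{1/2}\big).
\]
By A) this tends to zero along any exhaustion, locally uniformly in $(t,\nu)$. So the limit exists and is translation covariant. The derivatives converge by (\ref{apri}). In finite volume the logarithm $W$ of the partition function obeys
\[
\pa_tW=\tfrac12\sum_{y,z}j_t(y-z)\big(\pa_y\pa_zW+\pa_yW\pa_zW\big),\qquad \pa_y=\pa/\pa h(y).
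\]
Apply $\pa_x$, integrate in $t$ and take the limit. This gives (\ref{flow}). \qed

The proposition also applies to the Gaussian solution $m^0_t(h)=(G_t*h)(0)$. We define the scaling transformations
\begin{equation}\label{scal}
(\cR_Tm)_t(h)=e^{\De T}\,m_{t+T}\big(e^{-\De'T}h(e^{-T}\cdot)\big).
\end{equation}
They preserve the continuum version of (\ref{flow}). They turn the lattice version into the one where $\int_x$ is the Riemann sum of mesh $e^{-T}$. In terms of these sums the kernel of $\cR_Tm^0$ has Fourier transform
\[
\Big(\int_t^\infty|j_r|\,dr+\int_{-T}^t\big(|j_r|-\hat j_r(p)\big)dr\Big)^{-1}.
\]
The last integrand is at most $C|p|^2e^{(2-\al)r}$. So as $T\to\infty$ the kernels converge, weakly and with all moments, to a positive measure. This is $G_t$ in the continuum case. It is rotation invariant and obeys (\ref{gauss}), and the corresponding $m^0$ is fixed by all $\cR_T$.

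\medskip\noindent{\it Definition 1}: In either case, a family $m_t$ of smooth functionals of continuous, polynomially bounded fields is {\it admissible} if the following hold.\\
i) It is odd in $h$ and invariant under $h\mapsto h(-\,\cdot)$.\\
ii) $S_t:=Dm_t(0)$ is a positive measure with $|S_t|\le1.01\,|G_t|$.\\
iii) It satisfies (\ref{flow})--(\ref{apri}), with the constants of Proposition \ref{P1}.\\
Its {\it interaction part} is $u_t=m^0_t-m_t$.

\section{Test functions and norms}

\noindent{\it Definition 2}: $E_q$ is the space of $\psi\in C^2(\R^3)$ for which
\[
|\psi|_{t,q}=\max_{a\le2}\ \sup_x\ \ell^{\De'+a}\,|\nabla^a\psi(x)|\,(1+|x|/\ell)^{-q}
\]
is finite. A functional is {\it regular} if it is odd in $h$ and smooth on every $E_q$, with derivatives bounded by polynomials in $|h|_{t,q}$. For families this is required locally uniformly in $t$. A functional has {\it parity} $\pm$ if $F(h(-\,\cdot))=\pm F(h)$.

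\medskip All functionals below are regular. A test function of scale $t$ is small on the scale $s$:
\begin{equation}\label{gain}
L^\al|\psi|_{s,q}\le L^{-\De}|\psi|_{t,q}.
\end{equation}
The right side improves by a factor $CL^{-q}$ in two situations:
\begin{itemize}
\item[(T1)] $\psi$ vanishes for $|x|\le\ell$;
\item[(T2)] $q\in\{1,2\}$ and $\nabla^a\psi(0)=0$ for $a<q$.
\end{itemize}
For $|x|\ge\ell$ the factor comes from the ratio of the weights. For $|x|\le\ell$ it comes from Taylor's formula.

We also use the following fact about a random field $\zeta$.
\begin{itemize}
\item[(M)] Suppose that the suprema of $\ell^{\De'+a}|\nabla^a\zeta|$, $a\le2$, over cubes of side $\ell$ have all moments bounded, uniformly in the cube. Then all moments of $|\tau_y\zeta|_{t,1}$ are bounded, uniformly in $y$.
\end{itemize}
To see this, bound the $p$-th power of the weighted supremum, $p\ge4$, by the sum over cubes.

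\medskip\noindent{\it Definition 3}: Let $[F]^{p,Q}_{t,n}$ be the smallest $A$ such that
\[
|D^nF(h)[\psi_1,\dots,\psi_n]|\le A\,\ell^{-\De}\,(1+|h|_{t,1})^p\,|\psi_1|_{t,Q}\prod_{i=2}^n|\psi_i|_{t,0}.
\]
For $n=0$ no test functions occur. The {\it strong} and the {\it weak} norm are
\[
\|F\|_t=\max_{n\le5}\,[F]^{5,11}_{t,n},\qquad \|F\|'_t=\max_{n\le4}\,[F]^{10,5}_{t,n}.
\]
We omit the index $t$ when it is that of the functional.

\medskip Clearly $\|F\|'\le\|F\|$. Both norms are preserved by rotations and by (\ref{scal}). For admissible $m$, (\ref{flow}) and (\ref{apri}) bound $\|u_t\|$ and $\|\pa_tu_t\|$. The norms at $s$ and $t$ differ by at most a factor $L^C$, so $t\mapsto\|u_t\|$ is continuous.

The growth allowed to $\psi_1$ can be shared. For integers $q_i\ge0$ with $\sum q_i<Q$,
\begin{equation}\label{share}
|D^nF(h)[\psi_1,\dots,\psi_n]|\le C\,[F]^{p,Q}_{t,n}\,\ell^{-\De}(1+|h|_{t,1})^p\prod_i|\psi_i|_{t,q_i}.
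\end{equation}
Indeed, decompose each $\psi_i$ smoothly into pieces on which $1+|x|/\ell\asymp2^{k_i}$, and put the outermost piece in the first slot. The resulting factors $2^{\sum q_ik_i-Q\max k_i}$ are summable.

The nonlinearity of the flow is $B(F,F')=DF[j_tF']$. It satisfies
\begin{equation}\label{bil}
\|B(F,F')\|'\le C\,\|F\|\,\|F'\| .
\end{equation}
To prove this, take up to four derivatives and use $|\tau_z\psi|_{t,q}\le(1+|z|/\ell)^q|\psi|_{t,q}$. A derivative of $F'_z(h)$ grows in $z$ with exponent $10$ if it involves $\psi_1$, and with exponent $5$ otherwise. The operator $j_t$ smooths it and supplies the factor $\ell^{-\al}=\ell^{\De-\De'}$. The exponents of the arguments of the derivative of $F$ thus add up to $10$, and (\ref{share}) applies.

\section{Relevant terms and the linearized flow}

Let $m,m'$ be admissible, both on the lattice or both in the continuum. We study the linear equation
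\begin{equation}\label{lin}
\pa_tw=\tfrac12D^2_{j_t}w+Dw[j_tm]+Dm'[j_tw].
\end{equation}
It is solved by $w=m-m'$. In particular it is solved by $w=u$ when $m'=m^0$.

For $m=m'=m^0$ the solution is explicit. Let
\[
k_{s,t}=\exp_*\int_s^tG_r*j_r\,dr
\]
be the convolution exponential. Then $G_t=k_{s,t}*G_s$ and $|k_{s,t}|\asymp L^\al$. The probability measure $\bar k=k_{s,t}/|k_{s,t}|$ is a compound Poisson law. Its cumulants of order $p$, and hence its moments, are $O(\ell^p)$.

Let $\zeta_{s,t}$ be the stationary centred Gaussian field with covariance $\int_s^tk_{s,r}*j_r*k_{s,r}\,dr$, and let $Z_s=\zeta_{s,\infty}$. For every $a$ the variance of $\nabla^a\zeta_{s,t}(x)$ is at most $C_ae^{-2(\De'+a)s}$, uniformly in $t\le\infty$. By Sobolev's inequality (M) applies on the scale $s$. In law, $Z_s=k_{s,t}*Z_t+\zeta_{s,t}$ with independent summands. Define
\[
\cT_{s,t}F(h)=\int k_{s,t}(dy)\ \E\,F_y\big(k_{s,t}*h+\zeta_{s,t}\big).
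\]
Differentiating $r\mapsto\cT_{r,t}w_r$ shows that every regular solution of (\ref{lin}) obeys
\begin{equation}\label{duh}
w_t=\cT_{s,t}w_s-\int_s^t\cT_{r,t}\big(B(w_r,u_r)+B(u'_r,w_r)\big)\,dr .
\end{equation}

The relevant terms are the mass and the coupling constant,
\[
a_t(F)=\frac{\ell^{\al}}{|G_t|^2}\,\E\,DF(Z_t)[1],\qquad
g_t(F)=\frac{\ell^{\ep}}{6|G_t|^4}\,\E\,D^3F(Z_t)[1,1,1].
\]
The field $G_t*Z_t$ has covariance $C_t=\int_t^\infty\dot G_r\,dr$. With Wick ordering relative to $C_t$, put
\[
P_{1,t}(h)=\ell^{-\al}(G_t*G_t*h)(0),\qquad P_{3,t}(h)=\ell^{-\ep}\big(G_t*{:}(G_t*h)^3{:}\big)(0).
\]
The definitions give $\|P_{i,t}\|\le C$ and $|a_t(F)|+|g_t(F)|\le C\|F\|'_t$. They also show that $(a_t,g_t)$ is dual to $(P_{1,t},P_{3,t})$, and that
\begin{equation}\label{eig}
a_t\cT_{s,t}=L^\al a_s,\quad g_t\cT_{s,t}=L^\ep g_s,\quad
\cT_{s,t}P_{1,s}=L^\al P_{1,t},\quad \cT_{s,t}P_{3,s}=L^\ep P_{3,t}.
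\end{equation}
Hence the map $F\mapsto F^\perp=F-a(F)P_1-g(F)P_3$ commutes with $\cT$. We have moreover
\begin{equation}\label{gb}
|g_t(B(F,F'))|\le C\,\|F\|'\,\|F'\|' .
\end{equation}
Here at most four derivatives of $F$ occur. All their arguments but one are constant, and the remaining one is a stationary random field to which (M) applies.

Let $\phi=G_t*Z_t$. For a constant $\theta$, the expectation of ${:}(\phi_0+\theta)^2{:}\ {:}(\phi_y+\theta)^3{:}$ is $\theta^5+6\theta^3C_t(y)+6\theta C_t(y)^2$. This gives the one-loop coefficient
\begin{equation}\label{bt}
b_t:=g_t(B(P_3,P_3))=18\,\ell^{-\ep}\int_y\dot G_t(y)\,C_t(y),\qquad c\le b_t\le C .
\end{equation}
For the lower bound note that $\dot G_r\ge c\,\dot G_t$ for $t+1\le r\le t+2$. Half the mass of $\dot G_t$ lies in a ball of radius $C\ell$, so the Schwarz inequality gives $\int_y\dot G_t^2\ge c\,\ell^{2\al-3}=c\,\ell^\ep$. In the continuum $b_t=b$ is constant, by scaling.

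\begin{prop}\label{P2}
If $F$ has parity $+$, then $\|\cT_{s,t}F^\perp\|'_t\le CL^{-2/5}\|F\|'_s$. If $F$ has parity $-$, then $\|\cT_{s,t}F\|'_t\le CL^{\al-1}\|F\|'_s$.
\end{prop}

\proof
We may assume $\|F\|'_s=1$ and $a_s(F)=g_s(F)=0$. For parity $-$ the latter is automatic. With $k=k_{s,t}$ put $F^\sharp(h)=|k|\,\E F(|k|h+\zeta_{s,t})$. Then $\cT_{s,t}F(h)=\int\bar k(dy)F^\sharp_y(\bar k*h)$. By the moment bounds for $\bar k$ it suffices to estimate $\|F^\sharp\|'_t$.

We state bounds in units of $\ell^{-\De}$ and for normalized test functions. By (\ref{gain}), $D^nF^\sharp(h)$ is at most
\begin{equation}\label{crude}
CL^{\al+\De-n\De}\big(1+L^{-\De}|h|_{t,1}\big)^{10}.
\end{equation}
This suffices if $n=4$, where the exponent is $\ep-\De$. It also suffices if $|h|_{t,1}\ge L^\De$. The part of $\psi_1$ supported in $|x|\ge\ell$ gains $L^{-5}$ by (T1), which is again enough. There remains the case $n\le3$, $|h|_{t,1}\le L^\De$, with all $|\psi_i|_{t,0}\le C$.

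Let $Z'=\bar k*Z_t$. We iterate the identity
\[
D^nF^\sharp(h)=\E\,D^nF^\sharp(Z')+\E\int_0^1D^{n+1}F^\sharp\big(Z'+\theta(h-Z')\big)[h-Z']\,d\theta ,
\]
each time with an independent copy of $Z'$, until the fourth derivative is reached. At most four new test functions appear, each with growth exponent $1$. By (\ref{share}) and (\ref{crude}) the remainder is at most $CL^{\ep-\De}(1+|h|_{t,1})^4$.

The other terms are the forms $\E D^iF^\sharp(Z')=|k|^{i+1}\E D^iF(Z_s)$, $i\le3$, applied to test functions of exponent at most $1$. They vanish for even $i$, because $F$ is odd. For $i=3$ subtract from each test function its value at the origin. The term with three constants vanishes since $g_s(F)=0$. By (T2) and (\ref{share}) the others carry a factor $CL^{\ep-1}$. For $i=1$ the constant drops out since $a_s(F)=0$, and (T2) gives $CL^{\al-1}$. For parity $+$ the linear Taylor term drops out as well, and we get $CL^{\al-2}\le CL^{-2/5}$. \qed

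The bound (\ref{bil}) leads from the strong norm to the weak one. The next proposition leads back. It needs no smallness beyond admissibility, and it takes the place of a large field analysis.

\begin{prop}\label{P3}
There are constants $0<\ga\le1/5$ and $C$ such that every regular solution of (\ref{lin}) satisfies
\begin{equation}\label{ly}
\|w_t\|\le Ce^{-\ga(t-s)}\|w_s\|+C\sup_{s\le r\le t}e^{-\ga(t-r)}\|w_r\|' .
\end{equation}
\end{prop}

\proof
A) {\it Characteristics.} Fix $t$ and $h\in E_1$. For $r\le t$ let $\Xi_r$ be a centred Gaussian field of covariance $\int_r^tj_{r'}dr'$, with independent increments as $r$ decreases. Define $X$ and its variation $Y$ in the direction $\psi$ by
\begin{equation}\label{char}
X_r=h+\Xi_r+\int_r^tj_{r'}m_{r'}(X_{r'})\,dr',\qquad
Y_r=\psi+\int_r^tj_{r'}Dm_{r'}(X_{r'})[Y_{r'}]\,dr' .
\end{equation}
By (\ref{dom}) the drift is globally Lipschitz on $E_1$, so these equations have unique solutions.

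Let $K_{r,t}=\exp_*\int_r^tS_{r'}*j_{r'}\,dr'$, and define $K'$ in the same way from $m'$. After normalization these measures have moments $O(\ell^p)$, as for $k$. By (\ref{mass}) their masses are at most $Ce^{(\De'-0.7)(t-r)}$. On the support of $\int_x$, (\ref{dom}) and Gronwall's lemma give
\begin{align*}
|Y_r|&\le K_{r,t}*|\psi|,\\
|X_r|&\le K_{r,t}*|h|+|\Xi_r|+\int_r^tK_{r,r'}*j_{r'}*S_{r'}*|\Xi_{r'}|\,dr' .
\end{align*}
At each point the terms containing $\Xi$ have $L^p$ norms at most $C_pe^{-\De'r}$.

We reinsert these bounds in (\ref{char}), where spatial derivatives of the integrals fall on $j_{r'}$. If $\ell^{\De'+a}|\nabla^a\psi|\le\om$ pointwise for $a\le2$, we find
\begin{equation}\label{ybd}
e^{(\De'+a)r}|\nabla^aY_r(x)|\le Ce^{-0.7(t-r)}\sup_z\frac{\om(x+z)}{(1+|z|/\ell)^{12}} .
\end{equation}
The term containing $h$ is treated in the same way, and the terms containing $\Xi$ by (M). Hence, for $q\le11$,
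\begin{align}
|\tau_yY_r|_{r,q}&\le Ce^{-0.7(t-r)}(1+|y|/\ell)^q\,|\psi|_{t,q},\label{yq}\\
\E\,(1+|\tau_yX_r|_{r,1})^5&\le C(1+|y|/\ell)^5\big(1+e^{-0.7(t-r)}|h|_{t,1}\big)^5 .\label{xq}
\end{align}
Suppose now that $|\psi|_{t,11}\le1$ and that $\psi$ vanishes for $|x|\le L^{11}\ell$. Take $\om(x)=(1+|x|/\ell)^{11}$ outside that ball and $\om=0$ inside. Distinguishing $|x|\ge|z|$ from $|x|<|z|$, we get $\om(x+z)\le C(|x|/\ell)^{11}+CL^{-11}(|z|/\ell)^{12}$. So (\ref{ybd}) yields
\begin{equation}\label{yfar}
|\tau_yY_s|_{s,11}\le CL^{-0.7-11}(1+|y|/\ell)^{12}.
\end{equation}

B) {\it The differentiated equation.} Write $[w_r]_n=[w_r]^{5,11}_{r,n}$, and let $H_n$ be the supremum of $[w_r]_i$ over $s\le r\le t$ and $i<n$, with $H_0=0$. Differentiating (\ref{lin}) $n\le5$ times gives
\begin{align*}
\pa_rD^nw={}&\tfrac12D^2_{j}D^nw+D^{n+1}w[jm,\dots]+\sum_iD^nw[\dots,jDm[\psi_i],\dots]\\
&+Dm'[jD^nw]+U .
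\end{align*}
The terms of $U$ have one of the two forms
\[
D^iw\big[\dots,jD^{k}m[\dots]\big],\qquad D^km'\big[\dots,jD^iw[\dots]\big],\qquad i<n,\ k\ge2 .
\]
In the first, (\ref{apri}) bounds the inner field uniformly in $h$. Its growth exponent is $11$ if it contains $\psi_1$, and $0$ otherwise. In the second, (\ref{apri}) tolerates any growth of the inner field. So $U$ obeys the bound which defines $[\,\cdot\,]^{5,11}_{r,n}$, with constant $CH_n$.

Let $Y^i$ belong to $\psi_i$, and set $\xi_r(x)=D^nw_{r,x}(X_r)[Y^1_r,\dots,Y^n_r]$. The noise takes values in a weighted Sobolev space embedded in $E_1$, and $w$ is regular. So It\^o's formula applies, and its stochastic integral is a martingale. The first three terms of the differentiated equation cancel. Conditionally on the noise in $[r,t]$, the variable $\xi_r(x)$ is therefore the expectation of
\[
\xi_s(x)+\int_s^r\Big(Dm'_{r',x}(X_{r'})[j_{r'}\xi_{r'}]+U_{r',x}\Big)dr' ,
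\]
where $U$ is evaluated at $X$ and the $Y^i$. By (\ref{dom}) for $m'$ and Gronwall's lemma,
\begin{equation}\label{fk}
|D^nw_t(h)[\psi_1,\dots,\psi_n]|\le\big(K'_{s,t}*\E|\xi_s|\big)(0)+\int_s^t\big(K'_{r,t}*\E|U_r|\big)(0)\,dr .
\end{equation}

C) {\it Contraction.} We again use normalized test functions and units of $\ell^{-\De}$. By (\ref{yq}) and (\ref{xq}), the right side of (\ref{fk}) is at most
\begin{equation}\label{main}
CL^{2.3-0.7n}\big(1+L^{-0.7}|h|_{t,1}\big)^5[w_s]_n+C_L(1+|h|_{t,1})^5H_n ,
\end{equation}
where $C$ does not depend on $L$. The first term is at most $CL^{-1}(1+|h|_{t,1})^5[w_s]_n$ if $n=5$ or if $|h|_{t,1}\ge L$. By (\ref{yfar}) it can be replaced by the same quantity if $\psi_1$ vanishes for $|x|\le L^{11}\ell$.

After a smooth splitting of $\psi_1$, the remaining case is $n\le4$ and $|h|_{t,1}\le L$, with $\psi_1$ supported in $|x|\le2L^{11}\ell$. There the left side of (\ref{fk}) is at most $C_L\|w_t\|'$ by definition. For a large fixed value $t-s=T$ we thus have
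\[
[w_t]_n\le\tfrac12[w_s]_n+C\big(\|w_t\|'+H_n\big).
\]
For $t-s\le T$, (\ref{main}) gives $[w_t]_n\le C([w_s]_n+H_n)$. Choose $\ga\le1/5$ with $e^{\ga T}<2$. Iteration in $t$ and induction on $n=0,\dots,5$ prove (\ref{ly}). \qed

We combine these results. Let $w$ be a solution of parity $+$, and write $a_r=a_r(w_r)$, $g_r=g_r(w_r)$ and $\de_r=\|u_r\|+\|u'_r\|$. From (\ref{bil}), (\ref{duh}), (\ref{eig}) and Proposition \ref{P2},
\begin{gather}
\dot a_t=\al a_t+O(\de_t\|w_t\|),\qquad \dot g_t=\ep g_t-g_t\big(B(w_t,u_t)+B(u'_t,w_t)\big),\label{ode}\\
\|w^\perp_t\|'\le Ce^{-2\ga(t-s)}\|w_s\|+C\int_s^te^{-2\ga(t-r)}\de_r\|w_r\|\,dr .\label{perp}
\end{gather}
Insert (\ref{perp}) in (\ref{ly}) and take the supremum of $e^{\ga r}\|w_r\|$ over $[s,t]$. If $\de_r$ stays below a small constant $\de_0$, the integral can be absorbed, and
\begin{equation}\label{slave}
\|w_t\|\le Ce^{-\ga(t-s)}\|w_s\|+C\sup_{s\le r\le t}e^{-\ga(t-r)}\big(|a_r|+|g_r|\big).
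\end{equation}
For $w=u$, (\ref{gb}) and (\ref{bt}) turn the second equation of (\ref{ode}) into
\begin{equation}\label{beta}
\dot g_t=\ep g_t-b_tg_t^2+O\big((|a_t|+\|u_t^\perp\|')\,\|u_t\|\big).
\end{equation}

\section{The critical trajectory and its limit}

From now on $\ep$ and $\la$ are sufficiently small. Besides $g_t(u_t)$ we use the coupling at zero field,
\begin{equation}\label{gtil}
\tilde g_t=\frac{\ell^\ep}{6|G_t|^4}\,D^3u_t(0)[1,1,1]=g_t(u_t)+O(\|u_t^\perp\|') .
\end{equation}

\begin{prop}\label{P4}
For $\nu=\nu_c$ the lattice solution is admissible for all $t\ge0$. For all sufficiently large $t$ it satisfies
\begin{equation}\label{class}
\|u_t\|\le C\ep,\qquad \tilde g_t\ge c\,\ep .
\end{equation}
\end{prop}

\proof
A) {\it Boundary conditions at $t=0$.} Let $\nu=O(\la)$. Then $m_0$ is a function of the single variable $h=h(0)$, and Proposition \ref{P1} applies at $t=0$. Integration by parts gives
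\[
\kappa\,u_0=\av{\la\vp^3+\nu\vp}_{0,h}=\la\big(m_0^3+3m_0\pa_hm_0+\pa_h^2m_0\big)+\nu m_0 .
\]
By (\ref{apri}), $\|u_0\|\le C\la$. Substituting $m_0=h/\kappa-u_0$ on the right, we find
\[
g_0=\la+O(\la^2),\qquad a_0=\nu-\nu_0+O(\la^2),\qquad \nu_0=-3\la\big(\kappa^{-1}+C_0(0)\big).
\]
Similarly $\pa_\nu u_0=m_0\pa_hm_0+\frac12\pa_h^2m_0$ gives
\begin{equation}\label{dnu}
\|\pa_\nu u_0\|\le C,\qquad a_0(\pa_\nu u_0)=1+O(\la).
\end{equation}

B) {\it Bounds up to the exit time.} Let $\eta>0$ be a small constant, and let $\nu$ lie in $I=[\nu_0-2\eta\la,\nu_0+2\eta\la]$. Let $t_\nu\le\infty$ be the first time at which $|a_t|\ge\eta g_t$. We claim that, for a large constant $A$,
\begin{equation}\label{boot}
\chi_t<1.01\,|G_t|,\qquad \|u_t\|<Ag_t,\qquad g_t<A(\la+\ep)
\end{equation}
up to the time $t_\nu$. This is true at $t=0$, and all quantities are continuous. So it suffices to derive (\ref{boot}) at $t\le t_\nu$ from its validity on $[0,t)$.

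On that interval (\ref{ode}) gives $|\dot g|\le(\ep+CA^2g)g\le\ga g/2$. Hence (\ref{slave}) and then (\ref{perp}) yield
\begin{equation}\label{ug}
\|u_t\|\le Cg_t,\qquad \|u^\perp_t\|'\le C(e^{-\ga t}+g_t)\,g_t ,
\end{equation}
with $C$ independent of $A$. By (\ref{beta}),
\begin{equation}\label{gode}
\dot g_t=\ep g_t-\big(b_t+O(\eta+e^{-\ga t}+g_t)\big)g_t^2 .
\end{equation}
For small $\eta$, and beyond a fixed time, the bracket lies between two positive constants. Before that time $g_t\le C\la$. So $g_t\le C(\la+\ep)$, again independently of $A$. Finally $\chi_t=|G_t|-Du_t(0)[1]=|G_t|(1+O(\|u_t\|))$. This proves the claim.

C) {\it Tuning the mass.} Let $t_\nu<\infty$. By (\ref{lip}) and Proposition \ref{P1}, $a$ and $g$ are defined and continuous near $[0,t_\nu]\times\{\nu\}$. If $|a|=\eta g$ at $t_\nu$, then $\pa_t(|a|-\eta g)\ge\eta(\al-\ep)g-Cg^2>0$ there. So the values of $\nu$ which exit with $a>0$, and those which exit with $a<0$, form disjoint open subsets of $I$. Each contains an endpoint of $I$. Consequently some $\nu_*\in I$ has $t_{\nu_*}=\infty$.

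For this value (\ref{gode}) implies $c\ep\le g_t\le C\ep$ at large $t$. Then (\ref{ug}) and (\ref{gtil}) give (\ref{class}). Also $\chi_t\to\infty$, so $\nu_*\le\nu_c$.

D) {\it Identification of the critical point.} Let $\nu>\nu_*$ be close to $\nu_*$. Put $w=u(\nu)-u(\nu_*)$, and let $a,g$ now refer to $w$. Fix a large constant $A'$ and then a small constant $\de_1$, and suppose $\la+\ep\ll\de_1$. As long as $\|w_t\|\le\de_1$, both solutions are admissible and (\ref{slave}) applies.

By (\ref{dnu}), $\|w_0\|\le Ca_0$. While $\|w\|\le A'a$, (\ref{ode}) gives $a\le\dot a\le2a$. With this, (\ref{ode}) and (\ref{perp}) give
\[
|g_t|+\|w_t^\perp\|'\le C(e^{-t/2}+A'\de_1)\,a_t .
\]
Now (\ref{slave}) improves the assumed bound to $\|w\|\le Ca$, which therefore persists. So $\|w_t\|$ reaches $\de_1$ at a finite time $t$, and this time tends to infinity as $\nu\downarrow\nu_*$. At that time the term $a_tP_1$ dominates $w_t$ in the weak norm, and $Dw_t(0)[1]\ge c\de_1|G_t|$. Thus
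\[
\chi_t(\nu)\le\big(1+C(\la+\ep)-c\de_1\big)|G_t|<|G_t| .
\]
By (\ref{lip}) and (\ref{gauss}), $\chi_\infty^{-1}\ge\chi_t^{-1}-|G_t|^{-1}>0$. Hence $\nu_*=\nu_c$. \qed

\begin{prop}\label{P5}
There is exactly one admissible continuum solution $m^*$ which satisfies (\ref{class}) for all $t\in\R$. It is invariant under $O(3)$ and under all $\cR_T$. If $m$ is the critical lattice solution, then $\cR_Tm\to m^*$ as $T\to\infty$, pointwise and with all derivatives.
\end{prop}

\proof
A) {\it Compactness.} The functionals $\cR_Tm$ obey (\ref{apri}) uniformly in $T$, and the flow equation bounds their $t$-derivatives. A continuous field with growth exponent $q$ is a limit of compactly supported ones in the supremum norm with exponent $q+1$. So a countable set of fields is dense. By the Arzel\`a--Ascoli argument, every sequence $T\to\infty$ has a subsequence along which $(\cR_Tm)_t(h)$ converges, with all derivatives, for all $t$ and $h$.

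The functions $y\mapsto(\cR_Tm)_{t,y}(h)$ are locally equicontinuous, so the Riemann sums tend to integrals. We have seen that the Gaussian solutions converge. Hence the limit is an admissible continuum solution satisfying (\ref{class}) on $\R$.

B) {\it Uniqueness.} For such a solution, (\ref{perp}) with $s\to-\infty$ gives $\|u^\perp\|'\le C\ep^2$. The bounded function $a$ is found by integrating (\ref{ode}) down from $t=+\infty$, so $|a|\le C\ep^2$. By (\ref{gtil}) and (\ref{beta}),
\[
c\ep\le g_t\le C\ep,\qquad \dot g_t=g_t(\ep-bg_t)+O(\ep^3)\qquad(t\in\R).
\]
This forces $g_t=\ep/b+O(\ep^2)$. Otherwise $g$ would leave $[c\ep,C\ep]$ as $t\to-\infty$.

Let $w=u-u'$ be the difference of two such solutions, and put $M=\sup_t\|w_t\|<\infty$. The same two integrations give $|a(w)|+\|w^\perp\|'\le C\ep M$. Then (\ref{slave}) gives $M\le C\sup_t|g(w)|$. By (\ref{ode}) and (\ref{gb}),
\[
\pa_t\,g(w)=\big(\ep-b\,g(u)-b\,g(u')\big)g(w)+O(\ep^2M)=-\ep\,g(w)+O(\ep^2M).
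\]
Integrating from $-\infty$ we get $\sup|g(w)|\le C\ep M$. So $M\le C\ep M$, and $M=0$.

Rotations, reflections and the $\cR_T$ preserve the class of solutions considered, so they fix $m^*$. Uniqueness also removes the subsequences in A). \qed

\section{Scaling transformations and conformal invariance}

Let $v$ be a conformal Killing field on $\R^3$, and let $\si=\frac13{\rm div}\,v$ be its local rate of dilation. The fields $v$ are spanned by translations, rotations, the dilation and
\begin{equation}\label{sct}
v(x)=2(e\cdot x)\,x-|x|^2e,\qquad \si(x)=2\,e\cdot x,\qquad e\in\R^3 .
\end{equation}
All of them satisfy $(v(y)-v(z))\cdot(y-z)=\frac12(\si(y)+\si(z))|y-z|^2$. The generator acting on external fields, and its transpose, are
\[
\cL=v\cdot\nabla+\De'\si,\qquad \cL^T=-v\cdot\nabla-\De\si .
\]
The induced variation of the magnetization is $(\cK m)_x=(\cL^Tm)_x+Dm_x[\cL h]$. The transformation also changes the cutoff by a position dependent amount, which is described by the kernel
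\[
j^\si_t(y,z)=\tfrac12\big(\si(y)+\si(z)\big)\,j_t(y-z).
\]
Indeed $j_t$ is radial and $\pa_tj_t=-(2\De'+x\cdot\nabla)j_t$, so that
\begin{equation}\label{cov}
\cL j_t+j_t\cL^T=-\pa_tj^\si_t .
\end{equation}

\begin{prop}\label{P6}
For every conformal Killing field, every $t$ and every $h\in\bigcup_qE_q$, the fixed point satisfies the Ward identity $\cK m^*_t=\cN_{j^\si_t}(m^*_t)$.
\end{prop}

\proof
Write $m=m^*$ and $w^v=\cK m-\cN_{j^\si}(m)$. Let
\[
\cN'_c[w]_x=\tfrac12D_c^2w_x+Dw_x[cm]+Dm_x[cw]
\]
be the linearization of $\cN_c$ at $m$. In the Appendix we verify
\begin{equation}\label{comm}
\cN'_c[\cN_{c'}(m)]=\cN'_{c'}[\cN_c(m)],\qquad
\cN'_c[\cK m]=\cK\,\cN_c(m)+\cN_{\cL c+c\cL^T}(m).
\end{equation}
Together with (\ref{flow}) and (\ref{cov}) these identities give
\begin{equation}\label{wlin}
\pa_tw^v=\cK\,\cN_j(m)-\cN'_{j^\si}[\cN_j(m)]-\cN_{\pa_tj^\si}(m)=\cN'_j[w^v].
\end{equation}

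For translations and rotations $\si=0$, and $w^v=0$ by Euclidean covariance. For the dilation $\si=1$, and the derivative of $\cR_Tm=m$ at $T=0$ reads $\cK m=\pa_tm$. So $w^v=0$ for all affine $v$.

Now let $v$ be given by (\ref{sct}). Since $v(\cdot+x)-v$ is an affine conformal Killing field, we have $w^v_x(h)=w(\tau_xh)$ with
\[
w(h)=Dm(h)[\cL h]-\tfrac12D^2_{j^\si}m(h)-Dm(h)[j^\si m].
\]
Thus (\ref{wlin}) is equation (\ref{lin}) with $m'=m$. By (\ref{apri}), $w$ is regular and has finite strong norm. It has parity $-$, because $v$ is even and $\si$ is odd. Under $x\mapsto\ell x$ both $\cL$ and $\si$ acquire a factor $\ell$. So the scale invariance of $m$ gives $\|w_t\|=e^tM$ for some $M<\infty$.

We let $s\to-\infty$ in (\ref{duh}) and use the second part of Proposition \ref{P2}. Since $\al-1<1$, the boundary term vanishes, and
\[
\|w_t\|'\le C\ep\int_{-\infty}^te^{(\al-1)(t-r)}e^rM\,dr\le C\ep\,e^tM .
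\]
Proposition \ref{P3} with $t=0$ and $s\to-\infty$ now gives $M\le C\ep M$. Hence $M=0$. \qed

It remains to remove the infrared cutoff. Consider the infinite volume limit of (\ref{model}) at $\nu=\nu_c$, and put
\[
\Phi_R(f)=R^{\De-3}\sum_{x\in\Z^3}f(x/R)\,\vp_x,\qquad f\in C_c^\infty(\R^3).
\]
For a M\"obius transformation $\Gamma$ of $\R^3\cup\{\infty\}$ with $\Gamma(\infty)\notin{\rm supp}\,f$, let
\[
f^\Gamma=|\det D\Gamma|^{1-\De/3}\,f\circ\Gamma\ \in C_c^\infty(\R^3).
\]

\medskip\noindent{\bf Theorem}: {\it There is $\ep_0>0$ such that the following holds for $0<\ep\le\ep_0$ and $0<\la\le\ep_0$. There is a random tempered distribution $\Phi$ on $\R^3$, whose law does not depend on $\la$, such that for every $f\in C_c^\infty(\R^3)$ the variable $\Phi_R(f)$ converges to $\Phi(f)$ as $R\to\infty$, in law and with all moments. Moreover:\\
i) $\Phi(f^\Gamma)$ and $\Phi(f)$ have the same law, for every M\"obius transformation $\Gamma$ with $\Gamma(\infty)\notin{\rm supp}\,f$.\\
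ii) $\Phi$ is not Gaussian. Its covariance is a positive multiple of $|x-y|^{-2\De}$.\\
iii) $\Phi$ is reflection positive.}

\medskip By linearity in $f$, the convergence and statement i) extend to joint laws.

\medskip
\proof
A) {\it The infrared estimate.} On the lattice let $W_t(f)=\log\av{e^{\vp(f)}}_{t,0}$. For finite $t$,
\begin{equation}\label{Wt}
W_t(f)=\int_0^1d\theta\int_xf(x)\,m_{t,x}(\theta f).
\end{equation}
By (I4), $W_t(f)\le\frac12(|f|,S_\infty*|f|)$. Since $\sup_x(S_r*j_r*S_r)(x)\le Ce^{-2\De r}$, (\ref{leb}) gives for any $T\ge0$
\begin{equation}\label{var}
(|f|,S_\infty*|f|)\le Ce^{\al T}\|f\|_2^2+Ce^{-2\De T}\|f\|_1^2 .
\end{equation}
By (I1) the limits $\Lambda\uparrow\Z^3$ and $t\to\infty$ of the moments commute. With these bounds, the infinite volume measure exists and $W_t(f)\to W_\infty(f)$. Define
\[
\Theta^\si_t(f)=\int_0^1d\theta\int_xf(x)\,\cN_{j^\si_t}(m)_x(\theta f),
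\]
so that $\pa_tW_t=\Theta^1_t$. On the lattice the integrand is a $\theta$-derivative, and
\[
\Theta^\si_t(f)=\frac12\sum_{y,z}j_t^\si(y,z)\big(\av{\vp_y\vp_z}_{t,f}-\av{\vp_y\vp_z}_{t,0}\big).
\]
Using $\av{e^{\vp(f)}}_{t,0}\ge1$, then (I1), then (I4) in the field $|f|$, we get
\[
\big|\av{\vp_y\vp_z}_{t,f}-\av{\vp_y\vp_z}_{t,0}\big|
\le\av{\vp_y\vp_z;e^{\vp(|f|)}}_{t,0}
\le e^{W_t(|f|)}(S_t*|f|)(y)\,(S_t*|f|)(z).
\]
Now rescale by $\cR_T$, with $R=e^T$. Then (\ref{var}) is bounded uniformly in $T$. We have $\sup j_t\le C\ell^{-3-\al}$, and $S_t$ has mass $O(\ell^\al)$ and first moment $O(\ell^{\al+1})$. So in rescaled units, for $t\ge0$,
\begin{equation}\label{ir}
|\Theta^1_t(f)|\le C_f\,\ell^{-2\De},\qquad |\Theta^\si_t(f)|\le C_{f,\si}\,\ell^{1-2\De}\quad\mbox{for linear }\si .
\end{equation}
The constants depend on $f$ only through its supremum and the radius of its support. By Proposition \ref{P5} the bounds hold for $m^*$ as well.

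B) {\it Convergence.} Let $W_t^*$ be defined by (\ref{Wt}) from $m^*$. By Proposition \ref{P5} the rescaled $W_t$ converge to $W_t^*$. The first bound of (\ref{ir}) allows us to interchange this limit with $t\to\infty$. Hence
\[
\log\av{e^{\Phi_R(f)}}\to W^*(f):=\lim_{t\to\infty}W_t^*(f).
\]
Convergence of the Laplace transforms implies convergence in law and of all moments. By (\ref{var}), $0\le W^*(f)\le C(\|f\|_2^2+\|f\|_1^2)$. Minlos' theorem provides $\Phi$, whose law is determined by its moments. Since $m^*$ is unique, this law does not depend on $\la$. It is invariant under Euclidean motions, reflections and dilations.

C) {\it M\"obius invariance.} Take the Ward identity at $h=\theta f$, multiply by $f(x)$, and integrate over $x$ and over $\theta\in[0,1]$. By the symmetry in (\ref{dom}), the integrand on the left is $\pa_\theta\big[\theta\int_x(\cL f)(x)\,m^*_{t,x}(\theta f)\big]$. Therefore
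\[
DW_t^*(f)[\cL f]=\int_x(\cL f)(x)\,m^*_{t,x}(f)=\Theta_t^\si(f).
\]
Let $\Gamma_\theta$ be the flow of (\ref{sct}). Then $\pa_\theta f^{\Gamma_\theta}=\cL f^{\Gamma_\theta}$ as long as $\Gamma_\theta(\infty)$ has not met the support of $f$. Since $2\De>1$, integrating in $\theta$ and letting $t\to\infty$ in (\ref{ir}) gives $W^*(f^{\Gamma_\theta})=W^*(f)$.

The point $\Gamma_\theta(\infty)=-e/(\theta|e|^2)$ comes in from infinity along a half line. Let $\Gamma$ be given, with $P=\Gamma(\infty)$ finite. Suppose first that some half line from $P$ avoids ${\rm supp}\,f$. Choose the origin on its backward extension, and choose $e,\theta$ with $\Gamma_\theta(\infty)=P$. Then $\Gamma_\theta^{-1}\Gamma$ is a similarity, and i) follows for $f$.

For general $f$ fix $n$. Split $f$ by a partition of unity into pieces so small that any $n$ of them subtend a total solid angle less than $4\pi$ at $P$. The previous case applies to all linear combinations of $n$ pieces. So their mixed moments are invariant, and by multilinearity so is the $n$-th moment of $\Phi(f)$. This proves i).

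D) {\it The remaining properties.} Let $0\le f\le1$ be equal to $1$ on a large ball about the origin. By (I5) and the convergence just proved, the fourth cumulant of $\Phi(f)$ is at most
\[
\int_xf(x)\,D^3m^*_{0,x}(0)[f,f,f].
\]
The integrand is nonpositive by (I3). Near $x=0$ it is close to $D^3m_0^*(0)[1,1,1]=-6|G_0|^4\tilde g_0<0$, by (\ref{apri}). So the cumulant is strictly negative, and $\Phi$ is not Gaussian. The covariance is given by a nonzero positive measure which is Euclidean invariant and homogeneous of degree $-2\De$. This proves ii).

Finally, $|x|^{-3-\al}$ is a positive multiple of $\int_0^\infty\mu^{1+\al}\,e^{-\mu|x|}|x|^{-1}d\mu$, a superposition of free covariances. It is therefore a reflection positive kernel. By the standard criterion [FILS], the measure (\ref{model}) in a box symmetric about the plane $x_1=1/2$ is then reflection positive with respect to that plane. This property passes to both limits, which proves iii). \qed

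\appendix
\section{Two commutation identities}

We verify (\ref{comm}). All expressions converge by (\ref{apri}), since the kernels $c,c'$ are smooth and have finite range. For $h\in E_q$, the functions $x\mapsto D^nm_x(h)$ are continuously differentiable on $C^2$ arguments.

The Leibniz rule gives
\begin{align*}
\cN'_c[\cN_{c'}(m)]_x={}&\tfrac14D^2_cD^2_{c'}m_x+D^2m_x[cm,c'm]\\
&+\tfrac12DD^2_cm_x[c'm]+\tfrac12DD^2_{c'}m_x[cm]\\
&+Dm_x\big[c\,\cN_{c'}(m)+c'\cN_c(m)\big]+D^2_{cAc'}m_x .
\end{align*}
Here $A$ is the operator $\psi\mapsto(Dm_y[\psi])_y$, so that $cAc'$ has a smooth kernel of polynomial growth. All terms but the last are visibly symmetric in $c$ and $c'$. By (\ref{dom}), $A$ is symmetric, so $c'Ac$ is the transpose of $cAc'$. The two kernels have the same pairing with the symmetric form $D^2m_x$. This proves the first identity.

For the second, the Leibniz rule gives
\begin{align*}
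\cK\,\cN_c(m)={}&\tfrac12D^2_c\cL^Tm+D(\cL^Tm)[cm]+\tfrac12DD^2_cm[\cL h]\\
&+D^2m[\cL h,cm]+Dm\big[c\,Dm[\cL h]\big].
\end{align*}
The same five terms occur in $\cN'_c[\cK m]$, together with three more. Two arise when a derivative acts on the explicit $h$ in $Dm[\cL h]$. They are $\frac12D^2_{\cL c+c\cL^T}m$ and $Dm[\cL cm]$. The third is $Dm[c\cL^Tm]$. Their sum is $\cN_{\cL c+c\cL^T}(m)$.

\section*{References}

\begin{itemize}
\item[{[Ab1]}] A. Abdesselam, A complete renormalization group trajectory between two fixed points, Commun. Math. Phys. {\bf 276} (2007) 727--772.
\item[{[Ab2]}] A. Abdesselam, Towards three-dimensional conformal probability, $p$-Adic Numbers Ultrametric Anal. Appl. {\bf 10} (2018) 233--252.
\item[{[ACG]}] A. Abdesselam, A. Chandra and G. Guadagni, Rigorous quantum field theory functional integrals over the $p$-adics I: anomalous dimensions, arXiv:1302.5971.
\item[{[BaBo]}] R. Bauerschmidt and T. Bodineau, Log-Sobolev inequality for the continuum sine-Gordon model, Commun. Pure Appl. Math. {\bf 74} (2021) 2064--2113.
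\item[{[BaDa]}] R. Bauerschmidt and B. Dagallier, Log-Sobolev inequality for the $\vp^4_2$ and $\vp^4_3$ measures, Commun. Pure Appl. Math. {\bf 77} (2024) 2579--2612.
\item[{[BMS]}] D.C. Brydges, P.K. Mitter and B. Scoppola, Critical $(\Phi^4)_{3,\epsilon}$, Commun. Math. Phys. {\bf 240} (2003) 281--327.
\item[{[CHI]}] D. Chelkak, C. Hongler and K. Izyurov, Conformal invariance of spin correlations in the planar Ising model, Ann. of Math. {\bf 181} (2015) 1087--1138.
\item[{[CJN]}] F. Camia, J. Jiang and C.M. Newman, Monotonicity of Ursell functions in the Ising model, Commun. Math. Phys. {\bf 401} (2023) 2459--2482.
\item[{[DSS]}] J. Ding, J. Song and R. Sun, A new correlation inequality for Ising models with external fields, Probab. Theory Relat. Fields {\bf 186} (2023) 477--492.
\item[{[DTW]}] B. Delamotte, M. Tissier and N. Wschebor, Scale invariance implies conformal invariance for the three-dimensional Ising model, Phys. Rev. {\bf E93} (2016) 012144.
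\item[{[FILS]}] J. Fr\"ohlich, R. Israel, E.H. Lieb and B. Simon, Phase transitions and reflection positivity I, Commun. Math. Phys. {\bf 62} (1978) 1--34.
\item[{[FMN]}] M.E. Fisher, S. Ma and B.G. Nickel, Critical exponents for long-range interactions, Phys. Rev. Lett. {\bf 29} (1972) 917--920.
\item[{[GlJa]}] J. Glimm and A. Jaffe, \emph{Quantum Physics: A Functional Integral Point of View}, 2nd ed., Springer-Verlag 1987, Chapter 4.
\item[{[GMR]}] A. Giuliani, V. Mastropietro and S. Rychkov, Gentle introduction to rigorous Renormalization Group: a worked fermionic example, JHEP {\bf 01} (2021) 026.
\item[{[GuMe]}] M. Gubinelli and S.-J. Meyer, The FBSDE approach to sine-Gordon up to $6\pi$, arXiv:2401.13648.
\item[{[Hut]}] T. Hutchcroft, Critical long-range percolation I--III, preprints, 2025.
\item[{[KeLi]}] G. Keller and C. Liverani, Stability of the spectrum for transfer operators, Ann. Scuola Norm. Sup. Pisa Cl. Sci. {\bf 28} (1999) 141--152.
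\item[{[KoM\"u]}] Ch. Kopper and V.F. M\"uller, Renormalization proof for massive $\vp^4_4$ theory on Riemannian manifolds, Commun. Math. Phys. {\bf 275} (2007) 331--372, arXiv:math-ph/0609089.
\item[{[LSW]}] M. Lohmann, G. Slade and B.C. Wallace, Critical two-point function for long-range $O(n)$ models below the upper critical dimension, J. Stat. Phys. {\bf 169} (2017) 1132--1161.
\item[{[New]}] C.M. Newman, Normal fluctuations and the FKG inequalities, Commun. Math. Phys. {\bf 74} (1980) 119--128.
\item[{[Pan]}] R. Panis, Triviality of the scaling limits of critical Ising and $\vp^4$ models with effective dimension at least four, arXiv:2309.05797.
\item[{[Pol]}] J. Polchinski, Renormalization and effective Lagrangians, Nucl. Phys. {\bf B231} (1984) 269--295.
\item[{[PRRZ]}] M.F. Paulos, S. Rychkov, B.C. van Rees and B. Zan, Conformal invariance in the long-range Ising model, Nucl. Phys. {\bf B902} (2016) 246--291.
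\item[{[SiGr]}] B. Simon and R.B. Griffiths, The $(\phi^4)_2$ field theory as a classical Ising model, Commun. Math. Phys. {\bf 33} (1973) 145--164.
\item[{[Sla]}] G. Slade, Critical exponents for long-range $O(n)$ models below the upper critical dimension, Commun. Math. Phys. {\bf 358} (2018) 343--436.
\end{itemize}

\end{document}
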